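\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clai}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\FV}{\operatorname{FV}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sd}{\operatorname{Sd}}
\newcommand{\id}{\operatorname{id}}
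\newcommand{\bpr}{\noindent\textbf{Proof}: }
\newcommand{\epr}{~$\blacksquare$\medskip}

\title[High-dimensional fillings in polycyclic groups]{High-dimensional isoperimetric inequalities in polycyclic groups and solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the filling functions of a polycyclic group are linear up to a power of a logarithm in every dimension above the Hirsch length of its Fitting subgroup, and that this threshold is exact. For the groups $\Sol_{2m-1}$ and for Hilbert modular groups of degree $m$, we prove that the filling function is $v\log v$ in all dimensions from $m+1$ to $2m-1$. We also show that the dimension of the nilradical is monotone under coarse embeddings between real triangulable Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

We prove that cycles of high dimension in a polycyclic group are almost as easy to fill as in a hyperbolic group: a cycle of volume $v$ bounds a chain of volume at most $v$ times a power of $\log v$, as soon as its dimension reaches the Hirsch length of the Fitting subgroup. One dimension lower this fails. The main step is that, in a real triangulable Lie group whose nilradical has codimension $r$, the $(r-1)$-skeleton can be moved off any finite set at a polylogarithmic cost per cell. Poincar\'e duality turns this into a filling inequality.

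The problem of computing the higher filling functions of solvable groups and of non-uniform lattices goes back to Gromov \cite[Chapter 5]{G2}. For polycyclic groups of exponential growth, sharp results have been confined to the two ends of the range of dimensions. In the top dimension the answer is $v\log v$, by Varopoulos and Coulhon--Saloff-Coste \cite{CS} for the upper bound and by Pittet \cite{P1} for the lower bound. At the other end, much is known about Dehn functions \cite{Dr,CT}, and Young \cite{Y1} treated $\Sol_{2m-1}$ in dimensions below $m$. To our knowledge, the dimensions strictly between $m$ and $2m-1$ were open even for these groups. For nilpotent groups, see \cite{Y2,Gr,Pa}.

After fixing notation, we state two filling theorems below: a general one, and a sharp one under an additional hypothesis. We then apply them to Hilbert modular groups, and apply the main step to coarse embeddings. An example and two questions end the introduction.

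\subsection*{Notation and basic definitions}

Let $Y$ be a contractible Riemannian manifold, possibly with boundary, with cocompact isometry group. For $d\geq2$, the \emph{filling function} $\FV^d_Y(v)$ is the supremum, over integral Lipschitz $(d-1)$-cycles $z$ of mass at most $v$, of the infimal mass of an integral Lipschitz $d$-chain with boundary $z$. We write $f\preceq g$ if $f(v)\leq Cg(Cv)+Cv$ for some $C$ and all large $v$, and $f\approx g$ if $f\preceq g\preceq f$. If a group $\Gamma$ acts properly, cocompactly and isometrically on $Y$, the class of $\FV^d_Y$ depends only on $\Gamma$ and is denoted by $\FV^d_\Gamma$.

A Lie group is \emph{triangulable} if it is isomorphic to a closed connected group of real upper triangular matrices. Such groups always carry a left-invariant Riemannian metric in what follows. Every connected Lie group is quasi-isometric to one of them \cite{Co}. The \emph{Fitting subgroup} of a polycyclic group is its largest nilpotent normal subgroup.

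\subsection*{Main results}

\begin{ThmIntro}\label{main}
Let $\Gamma$ be a polycyclic group of Hirsch length $n$, whose Fitting subgroup has Hirsch length $q$.
\begin{itemize}
\item[(a)] There is $C$ such that
$$\FV^d_\Gamma(v)\preceq v(\log v)^C\qquad\text{for all } q<d\leq n.$$
\item[(b)] If $q\geq2$, then $\FV^q_\Gamma(v)\succeq v^{1+\varepsilon}$ for some $\varepsilon>0$.
\end{itemize}
Part (a) also holds for every triangulable Lie group of dimension $n$ whose nilradical has dimension $q$. Part (b) holds for such a group if it is unimodular.
\end{ThmIntro}

Thus $q$ is the last dimension in which the filling function of $\Gamma$ is not almost linear. We do not determine the best exponent $C$ in general, and it can be larger than $1$ (see the example below). It equals $1$ when the complementary low dimensions are Euclidean.

\begin{ThmIntro}\label{sharp}
Let $\Gamma$ be a polycyclic group of exponential growth and Hirsch length $n$, and let $0\leq j\leq n-2$. Assume that $\FV^{i+1}_\Gamma(v)\preceq v^{(i+1)/i}$ for $1\leq i\leq j$. Then
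$$\FV^{n-j}_\Gamma(v)\preceq v\log v.$$
\end{ThmIntro}

For $j=0$ the assumption is empty, and this is the classical inequality.

\subsection*{Application to $\Sol_{2m-1}$ and Hilbert modular groups}

Let $m\geq2$, and let $\Sol_{2m-1}=\R^m\rtimes\R^{m-1}$, where $\R^{m-1}$ acts as the group of positive diagonal matrices of determinant $1$.

\begin{CorIntro}\label{sol}
Let $\Lambda$ be either $\Sol_{2m-1}$, or $\mathrm{SL}_2(\mathcal O_K)$ where $\mathcal O_K$ is the ring of integers of a totally real number field of degree $m$. Then
$$\FV^d_\Lambda(v)\approx v\log v\qquad\text{for all } m<d\leq 2m-1.$$
\end{CorIntro}

For Hilbert modular groups, $\FV^d(v)$ was known to be $v^{d/(d-1)}$ when $d<m$ \cite{Y1}, and $\exp(v^{1/(m-1)})$ when $d=m$ \cite{P2,LY,Ko}. As their virtual cohomological dimension is $2m-1$, the corollary completes the list of their filling functions.

\subsection*{Application to coarse embeddings}

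A map is \emph{regular} if it is large-scale Lipschitz and the preimage of every unit ball is covered by a uniformly bounded number of unit balls. Between the groups considered here, coarse embeddings are regular.

\begin{ThmIntro}\label{embed}
Let $G'$ and $G$ be triangulable Lie groups with nilradicals $N'$ and $N$. If there is a regular map $G'\to G$, then $\dim N'\leq\dim N$. Likewise, the Hirsch length of the Fitting subgroup is monotone under regular maps between polycyclic groups.
\end{ThmIntro}

In particular $\dim N$ is a quasi-isometry invariant of $G$. The corresponding invariance for the exponential radical, which can be smaller than $N$, follows from Cornulier's work \cite{Co}. The closest earlier obstructions to regular maps are Hume's topological overlap profiles \cite{Hu}. His estimates give Theorem~\ref{embed}, for instance, when $G'$ is abelian and $G$ is a product of hyperbolic planes.

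\subsection*{A remark about the power of the logarithm}

Let $H$ be the Heisenberg group, with coordinates $(a,b,c)$ and left-invariant forms $da$, $db$, $dc-a\,db$. Let $G=\R^4\rtimes H$, where $H$ acts by $\mathrm{diag}(e^a,e^{-a},e^b,e^{-b})$. This group has polycyclic lattices, with $n=7$ and $q=5$. The form $\omega=dx_1\wedge\dots\wedge dx_4\wedge dc\wedge db$ is closed and left-invariant. Choose a disc in $H$ bounded by a horizontal loop with $\oint c\,db\neq0$, and let $D_L$ be its image under the Heisenberg dilation of ratio $L$. For a large constant $A$, the boundary of $[0,e^{AL}]^4\times D_L$ has mass $O(Le^{4AL})$, whereas the integral of $\omega$ over this chain has order $L^3e^{4AL}$. By Stokes' formula,
$$\FV^6_G(v)\succeq v(\log v)^2.$$

\subsection*{Open problems}

\begin{que}
What is the best exponent in Theorem~\ref{main}(a)? For instance, is $\FV^5(v)\approx v\log v$ for $\Sol_3\times\Sol_3$?
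\end{que}

\begin{que}
Does Theorem~\ref{main} have an analogue for solvable groups of finite rank and type $F_\infty$?
\end{que}

\section{Organization of the paper}

\begin{itemize}
\item Section~\ref{prelim} collects standard facts and reduces filling inequalities to a statement about low-dimensional skeleta.
\item Section~\ref{cosets} shows that a certain complex of cosets is highly acyclic.
\item Section~\ref{push} uses this to prove the main technical result, Proposition~\ref{pushprop}.
\item Section~\ref{mainsec} contains the proof of Theorem~\ref{main}.
\item Section~\ref{sharpsec} proves Theorem~\ref{sharp} and Corollary~\ref{sol}. It depends only on Section~\ref{prelim}.
\item Section~\ref{embedsec} proves Theorem~\ref{embed}.
\end{itemize}

\section{Preliminaries: roots, chains and duality}\label{prelim}

The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on the groups, triangulations and maps that have been fixed.

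\subsection{Roots}\label{roots}

Let $G$ be a triangulable group of dimension $n\geq1$, with left Haar measure $\mu$ and Lie algebra $\g$. The map $\exp:\g\to G$ is a diffeomorphism. Let $N$ be the nilradical, $\n$ its Lie algebra, $q=\dim N\geq1$ and $r=n-q$.

Fix a Cartan subalgebra $\h$, and let $\g=\bigoplus_\alpha\g_\alpha$ be the decomposition into generalized eigenspaces of $\h$. The roots $\alpha$ are real, $\g_0=\h$ is nilpotent, and $[\g_\alpha,\g_\beta]\subset\g_{\alpha+\beta}$. The ideal $\n$ is the sum of the $\g_\alpha$ with $\alpha\ne0$ and of the common kernel of the roots in $\h$. Choose a linear complement $\fa$ of this kernel in $\h$. Then $\dim\fa=r$, and the roots, viewed as linear forms on $\fa$, span $\fa^*$. For $\theta\in\fa$,
\begin{equation}\label{Ad}
\|\Ad(\exp\theta)|_{\g_\alpha}\|\leq C(1+|\theta|)^ne^{\alpha(\theta)}.
\end{equation}

The algebra $\g$ has a complete flag of ideals, and every ideal is graded by the roots. So there is a basis $Y_1,\dots,Y_n$, with $Y_i\in\g_{\alpha_i}$, such that $Y_i,\dots,Y_n$ span an ideal for each $i$. The map
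\begin{equation}\label{coord}
(t_1,\dots,t_n)\mapsto\exp(t_1Y_1)\cdots\exp(t_nY_n)
\end{equation}
is a diffeomorphism from $\R^n$ to $G$. For a subspace $W\subset\fa^*$, the subalgebra $\mathfrak l_W=\bigoplus_{\alpha\in W}\g_\alpha$ defines a closed subgroup $L_W=\exp\mathfrak l_W$. In the coordinates (\ref{coord}), it is given by $t_i=0$ for all $i$ such that $\alpha_i\notin W$.

Put $\chi=\alpha_1+\dots+\alpha_n$, so that $\det\Ad(\exp\theta)=e^{\chi(\theta)}$. If $G$ is unimodular then $\chi=0$.

\subsection{Polycyclic groups}

\begin{lem}\label{shadow}
Let $\Gamma$ be an infinite polycyclic group. A torsion-free subgroup of finite index acts freely, properly, cocompactly and isometrically on a unimodular triangulable group $G$. Moreover, $n=\dim G$ and $q=\dim N$ are the Hirsch lengths of $\Gamma$ and of its Fitting subgroup.
\end{lem}

\bpr Neither Hirsch length changes in a subgroup of finite index. So we may assume that $\Gamma$ is a cocompact lattice in a simply connected solvable Lie group $G_1$, whose dimension $n$ is then the Hirsch length of $\Gamma$ \cite[Chapters III--IV]{Ra}. Let $G$ be the real shadow of $G_1$ \cite{GW,CKL}. It is a triangulable group, isometric to $G_1$ for suitable left-invariant metrics, and its roots are the real parts of those of $G_1$. In particular $G$ is unimodular. The logarithms of the moduli of the eigenvalues of $\Ad$ define a homomorphism $\ell:G_1\to\R^n$, whose image has dimension $r=n-\dim N$.

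By Mostow's theorem \cite[Chapter III]{Ra}, $\Gamma$ meets the nilradical $N_1$ of $G_1$ in a lattice. Hence $\Ad(\gamma)$ has an integral characteristic polynomial for every $\gamma\in\Gamma$. Only finitely many such polynomials have all their roots in a given disc, so $\ell(\Gamma)$ is discrete, and therefore has rank $r$. For the same reason, a finite index subgroup of $\Gamma\cap\ker\ell$ is $\Ad$-unipotent, hence nilpotent, and it can be taken normal in $\Gamma$. Conversely, the Fitting subgroup is nilpotent and contains $\Gamma\cap N_1$. So it acts unipotently on the Lie algebra of $N_1$ and lies in $\ker\ell$. Its Hirsch length is thus $n-r$.\epr

\subsection{Chains and cochains}

Like every complete manifold of bounded geometry, $G$ has a smooth triangulation $X$ of bounded degree which, with regular unit simplices, is bi-Lipschitz to $G$ \cite{At,Bo}. Let $X^*$ be the dual cell decomposition. Chains and cochains have integer coefficients, except in Section~\ref{embedsec}, and $\|\cdot\|$ is the $\ell^1$-norm. By the Federer--Fleming deformation theorem \cite[Section 10.3]{Ep}, $\FV^d_G$ can be computed, up to $\approx$, with the cellular chains of either $X$ or $X^*$.

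\begin{lem}\label{local}
For every $R$ there is $R'$ such that the following holds.
\begin{itemize}
\item[(a)] A reduced cycle $z$ of $X$ or $X^*$ supported in a ball of radius $R$ bounds a chain of norm at most $R'\|z\|$ in the concentric ball of radius $R'$.
\item[(b)] Let $\Psi_0$ be an augmentation-preserving chain map from the $j$-skeleton of $X$ to $X$. Assume that each $\Psi_0\tau$ lies within distance $R$ of the simplex $\tau$ and has norm at most $M$. Then there is $P_0$ with $\partial P_0+P_0\partial=\Psi_0-\id$ in degrees $\leq j$, such that each $P_0\tau$ lies within distance $R'$ of $\tau$ and has norm at most $R'M$.
\end{itemize}
\end{lem}

\bpr Since $G$ is contractible and homogeneous, $z$ bounds in a ball of controlled radius. There are finitely many isomorphism types of the pairs of finite complexes involved. In each of them, fill the elements of a basis of the group of cycles and extend linearly. This gives (a). For (b), define $P_0\tau$ by induction on $\dim\tau$, applying (a) to $\Psi_0\tau-\tau-P_0\partial\tau$.\epr

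\subsection{A criterion for filling inequalities}

An orientation of $G$ identifies the $(n-j)$-chains of $X^*$ with the finitely supported $j$-cochains of $X$. This preserves norms and, up to sign, turns the boundary into the coboundary $\delta$. The use of a low-dimensional dual skeleton to fill high-dimensional cycles appears in Young's work on Heisenberg groups \cite{Y2}.

\begin{lem}\label{criterion}
Let $0\leq j\leq n-2$ and $a>0$. Assume that for every finitely supported $j$-cochain $b$ there are linear maps $\Psi$ and $P$, with $\partial P+P\partial=\Psi-\id$ on $C_j(X)$, such that
$$b\circ\Psi=0\qquad\text{and}\qquad\|(\delta b)\circ P\|\leq C\log^a(2+\|b\|)\,\|\delta b\|.$$
Then $\FV^{n-j}_G(v)\preceq v(\log v)^a$.
\end{lem}

\bpr An $(n-j-1)$-cycle of $X^*$ of norm $v$ corresponds to a cochain $\delta b$, and its fillings correspond to the finitely supported primitives of $\delta b$. Take $b$ of minimal norm among them. The cochain
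$$b'=-(\delta b)\circ P=b+\delta(b\circ P)$$
has integer values and finite norm, and $\delta b'=\delta b$. Hence
$$\|b\|\leq\|b'\|\leq Cv\log^a(2+\|b\|).$$
This gives first $\|b\|\leq Cv^2$, and then $\|b\|\leq Cv\log^a(2+v)$.\epr

\section{Complexes of cosets}\label{cosets}

By (\ref{Ad}), if $\theta\in\fa$ is annihilated by $W$, then right translation by $\exp(t\theta)$ distorts the left cosets of $L_W$ only polynomially in $t$. The aim of this section is to decompose any simplex of dimension less than $r$ into simplices that lie in such cosets.

\subsection{Weighted groups}

The following complexes are of the kind studied by Abels and Holz \cite{AH}.

\begin{defn}
A \emph{weighted group} is an abstract group $\cG$, with subgroups $U_1,\dots,U_n$ and vectors $\alpha_1,\dots,\alpha_n$ of a real vector space $V$, such that:
\begin{itemize}
\item the product map $U_1\times\dots\times U_n\to\cG$ is bijective, and each $U_i\cdots U_n$ is a normal subgroup;
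\item for each subspace $W\subset V$, the ordered product $L_W$ of those $U_i$ with $\alpha_i\in W$ is a subgroup.
\end{itemize}
For $k\geq0$, let $\Delta_k(\cG)$ be the simplicial complex whose simplices are the finite subsets of $\cG$ contained in a left coset of some $L_W$ with $\dim W\leq k$.
\end{defn}

\begin{lem}\label{acyclic}
The reduced homology of $\Delta_k(\cG)$ vanishes in degrees less than $k$.
\end{lem}

\bpr We argue by induction on $n$. The cases $n=0$ and $k=0$ are trivial, so let $n,k\geq1$. The subgroup $\cG'=U_2\cdots U_n$ is a weighted group, and $\Delta'=\Delta_k(\cG')$ is the subcomplex of $\Delta=\Delta_k(\cG)$ spanned by $\cG'$. Let $A\subset\Delta$ be the subcomplex obtained by using only the subspaces $W$ that contain $\alpha_1$, and let $A'=A\cap\Delta'$.

Consider the map $g'u\mapsto g'$, where $g'\in\cG'$ and $u\in U_1$. When $\alpha_1\in W$, it keeps every element in its left $L_W$-coset. So the straight-line homotopy is a deformation retraction of $A$ onto $A'$, and $A\cup\Delta'$ deformation retracts onto $\Delta'$. By induction, $A\cup\Delta'$ has no reduced homology in degrees less than $k$.

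If $\alpha_1\notin W$ then $L_W\subset\cG'$. Hence a simplex which is not in $A$ lies in a single coset $u\cG'$. The chain complex of the pair $(\Delta,A\cup\Delta')$ is therefore a direct sum of copies of that of $(\Delta',A')$, indexed by $U_1\setminus\{1\}$.

It remains to see that $H_i(\Delta',A')=0$ for $i<k$. If $\alpha_1=0$, then $A'=\Delta'$. Otherwise $A'$ is the complex $\Delta_{k-1}$ of $\cG'$, weighted by the images of the $\alpha_i$ in $V/\R\alpha_1$. By induction $\tilde H_i(\Delta')=\tilde H_{i-1}(A')=0$ for $i<k$, and the exact sequence of the pair concludes.\epr

\subsection{Directions}\label{directions}

We return to the notation of Section~\ref{roots} and assume that $r\geq1$. Let $\cW$ be the finite set of proper subspaces of $\fa^*$ that are spanned by roots, including $\{0\}$. Let $\lambda=\sum c_i\alpha_i$, where the $c_i$ are positive, close to $1$, and such that $\lambda$ belongs to no $W\in\cW$. This is possible because the roots span $\fa^*$. For $W\in\cW$, define
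$$\Theta_W=\{\theta\in\fa:\ \alpha(\theta)=0\text{ for all }\alpha\in W,\quad\lambda(\theta)=-1,\quad\chi(\theta)\leq0\}.$$
These sets are convex, and they decrease as $W$ increases.

They are also non-empty. If $\chi\in W$, this is because $\lambda\notin W$. If $\chi\notin W$, fix $\theta$ annihilated by $W$ with $\chi(\theta)<0$. Then $\lambda(\theta)<0$ provided that $\lambda$ is close enough to $\chi$, and a multiple of $\theta$ lies in $\Theta_W$.

Put $\Theta=\Theta_{\{0\}}$. Since $\lambda=-1$ on $\Theta$, every $\theta\in\Theta$ satisfies
\begin{equation}\label{theta}
\chi(\theta)\leq0\qquad\text{and}\qquad\min_i\alpha_i(\theta)\leq-c.
\end{equation}

\subsection{A universal decomposition of simplices}

We need a decomposition with a bounded number of terms, depending continuously on the vertices. As in the method of acyclic models, we obtain it by decomposing a universal simplex.

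Let $E_j$ be the set of continuous maps $\phi:G^{j+1}\to G$ such that $\phi(gg_0,\dots,gg_j)=g\phi(g_0,\dots,g_j)$. A tuple $((\phi_0,\theta_0),\dots,(\phi_i,\theta_i))$ of elements of $E_j\times\Theta$ is \emph{admissible} if there is $W\in\cW$ such that, for all $l$, the pointwise product $\phi_0^{-1}\phi_l$ takes its values in $L_W$ and $\theta_l\in\Theta_W$. The admissible tuples are the ordered simplices of a simplicial complex $\mathcal A_j$. Precomposing with the projection that omits the $l$-th variable gives simplicial maps $\epsilon_l:\mathcal A_{j-1}\to\mathcal A_j$, for $0\leq l\leq j$.

\begin{lem}\label{universal}
For $0\leq j\leq r-1$ there are ordered $j$-chains $\kappa_j$ of $\mathcal A_j$ such that $\kappa_0$ is a vertex and, for $j\geq1$,
$$\partial\kappa_j=\sum_{l=0}^j(-1)^l\epsilon_l\kappa_{j-1}.$$
\end{lem}

\bpr By induction, the right-hand side is a reduced cycle of degree $j-1\leq r-2$. So it suffices to show that $\tilde H_i(\mathcal A_j)=0$ for $i\leq r-2$.

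Setting $g_0=1$ identifies $E_j$ with the group $\cG$ of all continuous maps $G^j\to G$. By (\ref{coord}), $\cG$ is a weighted group, $U_i$ being the subgroup of maps with values in $\exp(\R Y_i)$. Forgetting the directions $\theta_l$ gives a simplicial map $\pi:\mathcal A_j\to\Delta_{r-1}(\cG)$.

Let $s$ be a simplex of $\Delta_{r-1}(\cG)$. There is a smallest $W(s)\in\cW$ such that $s$ lies in a coset of the corresponding subgroup. Let $K(s)\subset\mathcal A_j$ be the subcomplex spanned by $s\times\Theta$, and fix $\theta_s\in\Theta_{W(s)}$. If $\sigma$ is a simplex of $K(s)$, then $\Theta_{W(\pi\sigma)}$ contains both the directions of $\sigma$ and $\theta_s$. So the map $(\phi,\theta)\mapsto(\phi,\theta_s)$ is contiguous to the identity of $K(s)$. Its image is a simplex, hence $K(s)$ is contractible.

The acyclic carrier theorem now gives a chain map $\iota$ from $\Delta_{r-1}(\cG)$ to $\mathcal A_j$ carried by $K$. It also shows that $\iota\pi$ is homotopic to the identity, since both are carried by $\sigma\mapsto K(\pi\sigma)$. Thus $\pi$ is injective in homology, and Lemma~\ref{acyclic} applies.\epr

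\section{Pushing a skeleton off a finite set}\label{push}

\begin{prop}\label{pushprop}
Assume that $r\geq1$. There is a constant $C$ with the following property. Let $S$ be a finite set of simplices of $X$, let $\beta$ be a finitely supported cochain of degree between $1$ and $r$, and let $T=C\log(2+|S|)$. Then there are a chain map $\Psi$ and a homotopy $P$, defined on the $(r-1)$-skeleton of $X$ and satisfying $\partial P+P\partial=\Psi-\id$, such that:
\begin{itemize}
\item[(i)] no simplex of $S$ occurs in any of the chains $\Psi\tau$;
\item[(ii)] each $P\tau$ has norm at most $T^C$ and lies within distance $CT$ of $\tau$;
\item[(iii)] $\|\beta\circ P\|\leq T^C\|\beta\|$.
\end{itemize}
\end{prop}

We perturb the vertices at random, decompose the simplices by Lemma~\ref{universal}, and translate each piece on the right in its assigned direction. The random maps built from flats by Leuzinger and Young \cite{LY} play a comparable role in symmetric spaces.

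\subsection{Construction of the homotopy}

For $y_0,\dots,y_j\in G$, define a singular simplex $[y_0,\dots,y_j]$ inductively as the cone from $y_0$ over $[y_1,\dots,y_j]$, along the paths $s\mapsto y_0\exp(s\log(y_0^{-1}y))$. This standard construction is continuous, commutes with left translations, and is compatible with faces. The Lipschitz constant of the simplex is bounded in terms of the diameter of $\{y_0,\dots,y_j\}$. If the $y_l$ lie in a left coset of $L_W$, so does the whole simplex.

Let $T\geq2$. Order the vertices of $X$, and choose a point $g_x\in B(x,1)$ for each vertex $x$. For a simplex $\tau=(x_0,\dots,x_j)$ with $j\leq r-1$, put $g_\tau=(g_{x_0},\dots,g_{x_j})$. To each term $((\phi_l,\theta_l))_l$ of $\kappa_j$ we associate a map from the product of the standard $j$-simplex with $[0,T]$ to $G$:
$$H(p,t)=\sigma(p)\exp(t\theta(p)),\qquad\sigma=[\phi_0(g_\tau),\dots,\phi_j(g_\tau)],\qquad\theta(p)=\sum_lp_l\theta_l.$$
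The chains $\kappa_j$ have finitely many terms, and the $\phi_l$ are continuous and equivariant. So $\sigma$ is $C$-Lipschitz and lies within distance $C$ of $\tau$, and $|\theta(p)|\leq C$. By admissibility, $\sigma$ lies in a coset of some $L_W$ such that $\theta(p)\in\Theta_W$ for all $p$. Now
$$H^{-1}dH=\Ad(\exp(-t\theta))\,\sigma^{-1}d\sigma+\exp(-t\theta)\,d\exp(t\theta).$$
The first term is bounded by $T^C$ because of (\ref{Ad}), since $\sigma^{-1}d\sigma$ takes values in $\mathfrak l_W$. The second is bounded by $T^C$ because $\h$ is nilpotent. Hence $H$ is $T^C$-Lipschitz. Its image lies within distance $CT$ of $\tau$.

Summing the simplices $H(\cdot,t)$ over the terms of $\kappa_j$, we get a singular chain $\rho_t\tau$. Summing the maps $H$, with the usual triangulation of the prism, we get a singular chain $\Pi\tau$. By Lemma~\ref{universal}, $\rho_t$ is a chain map and $\partial\Pi+\Pi\partial=\rho_T-\rho_0$.

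To return to simplicial chains, let $\nu(y)$ be a vertex whose barycentric coordinate at $y\in G$ is maximal. There is $\varepsilon>0$ such that $\nu$ sends any set of diameter less than $\varepsilon$ into the vertex set of a simplex. So $\nu$, applied to vertices, is a chain map from singular simplices of diameter less than $\varepsilon$ to $C_*(X)$. Let $\Sd$ be barycentric subdivision, iterated $\lceil C\log T\rceil$ times so that all the simplices above become that small. Define
$$\Psi=\nu\,\Sd\,\rho_T,\qquad\Psi_0=\nu\,\Sd\,\rho_0,\qquad P_1=\nu\,\Sd\,\Pi.$$
Each of the chains $\Sd\rho_t\tau$ and $\Sd\Pi\tau$ has at most $T^C$ terms. Let $P_0$ be given by Lemma~\ref{local}(b), and put $P=P_0+P_1$. Then $\partial P+P\partial=\Psi-\id$ and (ii) holds. Since $P_0\tau$ stays within bounded distance of $\tau$, we also have $\|\beta\circ P_0\|\leq T^C\|\beta\|$.

It remains to choose $T$ and the points $g_x$ so that (i) holds and $\|\beta\circ P_1\|\leq T^C\|\beta\|$.

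\subsection{Two estimates}

Choose the $g_x\in B(x,1)$ independently and uniformly with respect to $\mu$. Fix $j\leq r-1$. The terms of $\Sd\Pi\tau$ and of $\Sd\rho_T\tau$ are indexed by a set of at most $T^C$ labels, which depends neither on the $j$-simplex $\tau$ nor on the $g_x$. For a given label, the first vertex of the corresponding term has the form
$$y_\tau=\psi(g_\tau)\,h,\qquad h=\exp(t\theta).$$
Here $\psi\in E_j$, $t\in[0,T]$ and $\theta\in\Theta$ depend only on the label, and $t=T$ for the terms of $\Sd\rho_T\tau$. The maps $\psi$ are uniformly bounded on bounded sets, and $|\theta|\leq C$.

\begin{lem}\label{estimates}
For every $R$ there is $C_R$ such that, for every label and every ball $B$ of radius $R$,
\begin{itemize}
\item[(a)] $\sum_\tau\PP(y_\tau\in B)\leq C_R$;
\item[(b)] if $t=T$, then $\PP(y_\tau\in B)\leq C_RT^ne^{-cT}$ for every $\tau$.
\end{itemize}
\end{lem}

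\bpr The law of $\psi(g_\tau)$ has bounded density with respect to $\mu$. Indeed, write $g_\tau=(g,gz_1,\dots,gz_j)$. This change of variables preserves the product Haar measure, the $z_l$ are bounded, and $\psi(g_\tau)=g\,\psi(1,z_1,\dots,z_j)$ is the right translate of $g$ by a bounded element. Hence
$$\PP(y_\tau\in B)\leq C\mu(B_\tau\cap Bh^{-1}),$$
where $B_\tau$ is a ball of radius $C$ around a vertex of $\tau$.

The balls $B_\tau$ have bounded overlap, and by (\ref{theta})
$$\mu(Bh^{-1})=\mu(hBh^{-1})=e^{t\chi(\theta)}\mu(B)\leq\mu(B).$$
This proves (a).

For (b), let $y,y'\in B_\tau\cap Bh^{-1}$ and $Y=\log(y^{-1}y')$. Both $Y$ and $\Ad(h^{-1})Y$ are bounded in terms of $R$. By (\ref{theta}), some root satisfies $\alpha(\theta)\leq-c$. By (\ref{Ad}), the component of $Y$ in $\g_\alpha$ has norm at most $C_RT^ne^{-cT}$. So, for fixed $y$, the set of possible $y'$ has measure at most $C_RT^ne^{-cT}$.\epr

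\subsection{Proof of Proposition~\ref{pushprop}}

Let $\mathcal B_\tau$ be the event that, for some term of $\Sd\rho_T\tau$, the point $y_\tau$ lies in a simplex that meets a simplex of $S$. If none of these events occurs, then (i) holds. Only finitely many of them are non-empty. Let $D$ be a bound for the number of simplices meeting a given simplex. By Lemma~\ref{estimates}(b),
$$\PP(\mathcal B_\tau)\leq|S|\,T^Ce^{-cT}\leq\frac1{4D}$$
when $T$ is a large enough multiple of $\log(2+|S|)$. We fix such a $T$.

We use the Lov\'asz local lemma \cite{EL} in its conditional form \cite{HSS}, and recall the proof. For a finite set $I$ of simplices, let $\Omega_I$ be the event that no $\mathcal B_\tau$ with $\tau\in I$ occurs.

\begin{clai}
We have $\PP(\Omega_I)>0$. Moreover $\PP(\mathcal E\mid\Omega_I)\leq2\PP(\mathcal E)$ for every event $\mathcal E$ determined by $g_\tau$ for a single simplex $\tau$.
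\end{clai}

\bpr We argue by induction on $|I|$. Positivity follows from the induction hypothesis applied to one of the events $\mathcal B_\tau$. Let $J\subset I$ consist of the simplices disjoint from $\tau$, so that $\mathcal E$ is independent of $\Omega_J$. If $J=I$ there is nothing more to prove. Otherwise, by induction,
$$\PP(\mathcal E\mid\Omega_I)\leq\frac{\PP(\mathcal E\mid\Omega_J)}{\PP(\Omega_{I\setminus J}\mid\Omega_J)}\leq\frac{\PP(\mathcal E)}{1-2D/(4D)}=2\PP(\mathcal E),$$
as claimed.\epr

Condition on the event $\Omega$ that no $\mathcal B_\tau$ occurs. The coefficient of a simplex $u$ in $P_1\tau$ is bounded in absolute value by the number of labels for which $y_\tau$ is within distance $C$ of $u$. By the claim and Lemma~\ref{estimates}(a),
$$\EE\big(\|\beta\circ P_1\|\ \big|\ \Omega\big)\leq2\sum_u|\beta(u)|\sum_{\text{labels}}\sum_\tau\PP\big(d(y_\tau,u)\leq C\big)\leq T^C\|\beta\|.$$
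So some outcome in $\Omega$ satisfies (iii).\epr

\section{Almost linear filling functions}\label{mainsec}

We prove Theorem~\ref{main}. By Lemma~\ref{shadow}, it is enough to consider a triangulable group $G$.

\subsection{The upper bound}

Let $q<d\leq n$ and $j=n-d$, so that $0\leq j\leq r-1$. Given a finitely supported $j$-cochain $b$, apply Proposition~\ref{pushprop} with $S$ the support of $b$ and $\beta=\delta b$. As $|S|\leq\|b\|$, properties (i) and (iii) are the hypotheses of Lemma~\ref{criterion}. This proves (a).\epr

\subsection{Sharpness of the threshold}

Assume that $G$ is unimodular and $q\geq2$. The map $(y,\theta)\mapsto y\exp\theta$ is a diffeomorphism $N\times\fa\to G$. Let $p:G\to N$ be the first coordinate, and let $\mu_N$ be a Haar measure on $N$.

\begin{lem}\label{project}
Let $B$ be the unit ball of $G$ centered at $y\exp\theta$, and let $B'$ be any unit ball of $N$. Then
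$$\mu_N(p(B))\leq(2+|\theta|)^C,\qquad\mu_N(p(B)\cap B')\leq(2+|\theta|)^Ce^{-c|\theta|}.$$
\end{lem}

\bpr A point of $B$ can be written $y\exp(\theta)\,y'\exp\theta'$ with $y'\in N$ and $\theta'\in\fa$ bounded. Its image under $p$ is $y\exp(\theta)\,y'y''\exp(-\theta)$, where
$$y''=\exp(\theta')\exp(-\theta-\theta')\exp(\theta)\in N.$$
The group laws of $\exp\h$ and of $N$ are polynomial in exponential coordinates. Hence $p(B)\subset y\exp(\Ad(\exp\theta)D)$, where $D$ is a ball around $0$ in $\n$ of radius $(2+|\theta|)^C$. Since $\chi=0$, this gives the first bound.

The roots span $\fa^*$ and add up to zero, so one of them satisfies $\alpha(\theta)\leq-c|\theta|$. Two points of $p(B)\cap B'$ differ by $\exp Y$, where $|Y|\leq C$ and $|\Ad(\exp(-\theta))Y|\leq(2+|\theta|)^C$. The second bound follows from (\ref{Ad}), applied to the component of $Y$ in $\g_\alpha$.\epr

The balls $B_N(R)$ of $N$, for its own metric, have volume of order $R^Q$ for some $Q\geq q$. Fix a triangulation of $N$ of bounded geometry. By the pigeonhole principle, for large $R$ there is a union of $q$-simplices $\Omega$, with $B_N(R)\subset\Omega\subset B_N(3R)$, whose boundary has mass at most $CR^{Q-1}$.

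Suppose that $\partial\Omega$ has a filling of mass $M$ in $G$. By the deformation theorem, it has a filling $Z$ whose support is covered by $C(M+R^{Q-1})$ unit balls. The chains $p_*Z$ and $\Omega$ have top dimension in $N\cong\R^q$ and have the same boundary. Hence the image under $p$ of the support of $Z$ contains $\Omega$.

Since $\Omega$ is covered by $CR^Q$ unit balls of $N$, Lemma~\ref{project} shows that every unit ball $B$ of $G$ satisfies
$$\mu_N(p(B)\cap\Omega)\leq\sup_{t\geq0}\,(2+t)^C\min\{1,CR^Qe^{-ct}\}\leq(\log R)^C.$$
Therefore $R^Q\leq(M+R^{Q-1})(\log R)^C$, and
$$\FV^q_G(v)\succeq v^{Q/(Q-1)}(\log v)^{-C}.$$
This proves (b).\epr

\section{The sharp inequality}\label{sharpsec}

Let $\Gamma$ and $j$ be as in Theorem~\ref{sharp}, and put $k=j+1$. By Lemma~\ref{shadow} we may assume that $\Gamma$ is torsion-free and acts freely and cocompactly on $G$. We take $X$ to be $\Gamma$-invariant. After a barycentric subdivision, the vertices of each simplex are ordered in an invariant way, compatible with faces. Let $x\mapsto\bar x$ be an equivariant map from the vertices of $X$ to $\Gamma$, and let $B(s)$ be the ball of radius $s$ around $1$ for a left-invariant word metric on $\Gamma$.

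We shall approximate the $j$-skeleton at all scales from $1$ to $T$, as in the multiscale form of the Federer--Fleming argument used in \cite{Y1,Y2}. Here the approximations are random and come from F\o lner pairs.

\subsection{F\o lner pairs and random centers}

Tessera proved that polycyclic groups have controlled F\o lner pairs (\cite{T1}, see also \cite{T2}). We use this in the following form: there are finite non-empty sets $K_s\subset\Gamma$, $s\geq1$, such that
\begin{equation}\label{pairs}
K_s\subset B(Cs)\qquad\text{and}\qquad|K_sB(2s)|\leq C|K_s|.
\end{equation}
Let $I=\Gamma\times\{1,2,4,8,\dots\}$. Fix a Lipschitz function $\eta:\R\to[0,1]$, equal to $1$ on $[1,2]$ and supported in $[1/2,4]$. For $i=(\gamma,s)\in I$, a vertex $x$ and an integer $t\geq1$, put
$$w_i=\frac1{|K_s|},\qquad f_i(x,t)=\eta(t/s)\,\max\Big\{0,\,1-\frac{d(\bar x,\gamma K_s)}s\Big\}.$$
For given $t$, only boundedly many values of $s$ contribute, all comparable to $t$. So (\ref{pairs}) gives
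\begin{equation}\label{weights}
\sum_{i:\,f_i(x,t)=1}w_i\geq1,\qquad\sum_{i:\,f_i(x,t)>0}w_i\leq C.
\end{equation}
Moreover, for each simplex $\tau$, the function $f_i$ varies by at most $C/t$ on the vertices of $\tau\times[t,t+1]$.

Let $(e_i)_{i\in I}$ be independent exponential random variables of mean $1$. The \emph{winner} at $(x,t)$ is the index $i$ that minimizes $e_i/(w_if_i(x,t)^k)$. This is the rounding by exponential clocks of \cite{BNS}. Let $\gamma(x,t)\in\Gamma$ be the first coordinate of the winner. It lies within distance $Ct$ of $\bar x$.

\begin{lem}\label{clocks}
Given $k+1$ vertices of $\tau\times[t,t+1]$, the probability that their winners are pairwise distinct is at most $Ct^{-k}$.
\end{lem}

\bpr Let $f_i^+$ be the maximum of $f_i$ over these vertices, and let $\varepsilon=C/t$ be the above bound for the variation of the $f_i$. Discard the indices with $f_i^+=0$. The variables $Z_i=e_i/(w_i(f_i^+)^k)$ are independent and exponential, and by (\ref{weights}) the sum $\Lambda$ of their rates is at least $1$. Let $Z$ be their minimum, attained at the index $a$. Then $\PP(a=i)=w_i(f_i^+)^k/\Lambda$, and $Z$ is exponential of rate $\Lambda$ and independent of $a$. Given $a$ and $Z$, the differences $Z_i-Z$, for $i\ne a$, are independent and exponential with the original rates.

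Suppose that $f_a^+\geq2\varepsilon$. If $i$ wins at one of our vertices, comparing it with $a$ at that vertex gives
$$Z_i\leq Z(1-\varepsilon/f_a^+)^{-k}\leq Z(1+C\varepsilon/f_a^+).$$
If the winners are distinct, at least $k$ indices other than $a$ satisfy this inequality. Given $a$ and $Z$, this has probability at most $(C\varepsilon\Lambda Z/f_a^+)^k/k!$. Integrating over $Z$ gives the bound $(C\varepsilon/f_a^+)^k$. Taking $C\geq2$, this bound is also valid when $f_a^+<2\varepsilon$. Summing over $a$, we obtain at most $(C\varepsilon)^k\sum_iw_i/\Lambda$, and (\ref{weights}) concludes.\epr

\subsection{Proof of Theorem~\ref{sharp}}

Consider the oriented chain complex of the full simplex with vertex set $\Gamma$, in which a tuple with a repeated entry is zero. In degrees at most $k$, there is an equivariant chain map $F$ from this complex to $C_*(X)$, sending vertices to vertices, such that
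\begin{equation}\label{F}
\|F(\gamma_0,\dots,\gamma_i)\|\leq C\operatorname{diam}\{\gamma_0,\dots,\gamma_i\}^i.
\end{equation}
Indeed, $\Gamma$ acts freely on its finite non-empty subsets, so it suffices to define $F$ on one simplex in each orbit. For edges we take shortest paths. In higher degrees we fill the image of the boundary, using the assumed Euclidean inequalities.

For an integer $T\geq2$ and a simplex $\tau=(x_0,\dots,x_i)$ with $i\leq j$, define
\begin{align*}
\Psi_t\tau&=F\big(\gamma(x_0,t),\dots,\gamma(x_i,t)\big),\\
P_1\tau&=\sum_{t=1}^{T-1}\sum_{l=0}^i(-1)^lF\big(\gamma(x_0,t),\dots,\gamma(x_l,t),\gamma(x_l,t+1),\dots,\gamma(x_i,t+1)\big).
\end{align*}
Then $\partial P_1+P_1\partial=\Psi_T-\Psi_1$. If $\dim\tau=j$, a term of index $t$ has norm at most $Ct^k$ by (\ref{F}). By Lemma~\ref{clocks}, it is non-zero with probability at most $Ct^{-k}$. So $\EE\|P_1\tau\|\leq CT$.

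The law of the construction is $\Gamma$-invariant. Let $\mathcal R$ be a finite set of representatives for the orbits of $j$-simplices. For each $k$-simplex $u$, we have the mass transport identity
\begin{equation}\label{transport}
\sum_\tau\EE|\langle P_1\tau,u\rangle|=\sum_{\tau\in\mathcal R}\sum_{\gamma\in\Gamma}\EE|\langle P_1\tau,\gamma^{-1}u\rangle|\leq CT.
\end{equation}
Hence $\EE\|\beta\circ P_1\|\leq CT\|\beta\|$ for every finitely supported $k$-cochain $\beta$.

\begin{clai}\label{sparse}
For large $T$, the probability that a given $j$-simplex $u$ occurs in at least one of the chains $\Psi_T\tau$ is at most $T^Ce^{-cT}$.
\end{clai}

\bpr Call an index $i$ \emph{early} if $e_i\leq Tw_i$. This has probability at most $Tw_i$. By (\ref{weights}), the winner at $(x,T)$ is early except with probability at most $e^{-T}$. Arguing as in (\ref{transport}), the probability that $u$ occurs in $\Psi_T\tau$ for some $\tau$ having a winner which is not early is at most $CT^je^{-T}$.

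For $y\in\Gamma$, consider the early indices $(\gamma,s)$ such that $T/4\leq s\leq2T$ and $y\in\gamma K_sB(2s)$. Let $\mathcal T_y$ be the family of all sets of $j+1$ such indices. By (\ref{pairs}) and independence, $\EE|\mathcal T_y|\leq(CT)^{j+1}$. Applying $F$ to the first coordinates of a member of $\mathcal T_y$ gives, up to sign, a chain of norm at most $CT^j$. Let $\mathcal N_y(u)$ be the number of members whose chain contains $u$. By invariance,
$$\EE\sum_{y\in\Gamma}\mathcal N_y(u)=\EE\sum_{y\in\Gamma}\mathcal N_1(y^{-1}u)\leq CT^{2j+1}.$$

Suppose now that $u$ occurs in $\Psi_T\tau$, where $\tau=(x_0,\dots,x_j)$, and that the winners at the points $(x_l,T)$ are all early. They are distinct, because $\Psi_T\tau\ne0$. The winner $(\gamma,s)$ at $(x_l,T)$ satisfies $\bar x_l\in\gamma K_sB(s)$ and $T/4\leq s\leq2T$. So the set of winners belongs to $\mathcal T_y$ for every $y$ within distance $T/4-C$ of $\bar x_0$. By exponential growth, $\sum_y\mathcal N_y(u)\geq e^{cT}$. Markov's inequality finishes the proof.\epr

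Let $b$ be a finitely supported $j$-cochain, and let $T=\lceil C\log(2+\|b\|)\rceil$ with $C$ large. By Claim~\ref{sparse}, $b\circ\Psi_T=0$ with probability greater than $1/2$. By Markov's inequality, $\|(\delta b)\circ P_1\|\leq CT\|\delta b\|$ with probability at least $1/2$. Fix an outcome where both hold.

The chains $\Psi_1\tau$ have bounded norm and lie within bounded distance of $\tau$. So Lemma~\ref{local}(b) gives a homotopy $P_0$ from $\id$ to $\Psi_1$ with $\|(\delta b)\circ P_0\|\leq C\|\delta b\|$. Lemma~\ref{criterion} applies to $\Psi_T$ and $P_0+P_1$, with $a=1$.\epr

\subsection{Proof of Corollary~\ref{sol}}

Let $m<d\leq2m-1$. Write the metric of $(\HH^2)^m$ as $\sum_l(e^{-2a_l}dx_l^2+da_l^2)$. Then $\Sol_{2m-1}$ is the horosphere $\{\sum a_l=0\}$, with its induced Riemannian metric.

By Dirichlet's unit theorem, $\Sol_{2m-1}$ has a cocompact lattice $\Z^m\rtimes\Z^{m-1}$, which has exponential growth. Young \cite{Y1} proved that $\Sol_{2m-1}$ satisfies $\FV^{i+1}(v)\preceq v^{(i+1)/i}$ for $1\leq i\leq m-2$. So Theorem~\ref{sharp} applies with $j=2m-1-d$, and gives the upper bound.

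For the lower bound, put $i=d-m$. The form
$$\omega=dx_1\wedge\dots\wedge dx_m\wedge da_1\wedge\dots\wedge da_i$$
is closed and left-invariant on $\Sol_{2m-1}$. For large $L$, consider the box
$$0\leq x_1,\dots,x_m\leq e^{2mL},\qquad0\leq a_1,\dots,a_i\leq L,\qquad a_{i+1}=\dots=a_{m-1}=0.$$
The integral of $\omega$ over it is $V=L^ie^{2m^2L}$. The faces $\{a_l=\mathrm{const}\}$ have mass at most $CV/L$. The faces $\{x_l=\mathrm{const}\}$ have mass at most $CVe^{-mL}$, because $|a_l|\leq mL$ on the box. By Stokes' formula $\FV^d(CV/L)\geq cV$, that is, $\FV^d(v)\succeq v\log v$.

A Hilbert modular group acts properly and cocompactly on the complement $Y$ in $(\HH^2)^m$ of a locally finite family of open horoballs with disjoint closures, each congruent to $\{\sum a_l>0\}$ (see \cite{P2}). The nearest point projection onto one closed horoball is $1$-Lipschitz and retracts $Y$ onto the corresponding horosphere. So the lower bound passes to $Y$.

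Conversely, let $z$ be a $(d-1)$-cycle of mass $v$ in $Y$. Since $d-1$ is at least the rank $m$, Leuzinger's linear isoperimetric inequality \cite{Le} gives a filling of mass at most $Cv$ in $(\HH^2)^m$. By the coarea inequality, we can cut this filling at some depth in $(0,1)$ inside the horoballs, along cycles of total mass at most $Cv$. Discard the deeper part, and retract the rest onto $Y$ by a $C$-Lipschitz map. This gives a homology in $Y$, of mass at most $Cv$, between $z$ and a finite sum of cycles $z_l$ in the horospheres, whose masses satisfy $\sum v_l\leq Cv$. Each $z_l$ has a filling of mass at most $Cv_l\log(2+v_l)$ in its horosphere. Here we use the deformation theorem, which covers small $v_l$ and allows us to pass between integral currents and Lipschitz chains. The total mass is at most $Cv\log(2+v)$.\epr

\section{Coarse embeddings}\label{embedsec}

We prove Theorem~\ref{embed}. The statement about polycyclic groups follows from the one about Lie groups by Lemma~\ref{shadow}, and the case where $G$ is trivial is clear. The inclusion of $N'$ in $G'$ is a coarse embedding. So we must rule out a regular map $f:M\to G$, where $M$ is a simply connected nilpotent Lie group with $\dim M>q$. We combine Proposition~\ref{pushprop} with the inductive filling argument of Gromov's waist inequality \cite{G1}.

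Fix a triangulation of $M$ of bounded geometry and a vertex $o\in M$. In this section the coefficients are $\Z/2\Z$, and $|\xi|$ denotes the size of the support of a cochain $\xi$. Let $R$ be large. We call a quantity \emph{small} if it is at most $(\log R)^C$.

\begin{lem}\label{clusters}
Let $\xi$ be a cochain on $M$ of degree less than $\dim M$. Assume that $|\xi|$ is small and that $\delta\xi=0$ on $B(o,R_1)$. Then there is a cochain $\zeta$, with $|\zeta|$ small, such that $\xi=\delta\zeta$ on $B(o,R_2)$, where $R_1-R_2$ is small. If the support of $\xi$ misses $B(o,R_1)$, we can take $\zeta=0$. In degree $0$, the conclusion means that $\xi=0$ on $B(o,R_2)$.
\end{lem}

\bpr Call two simplices adjacent if they are faces of a common simplex, and split $\xi$ along the connected components of its support. The pieces have small diameter, and their coboundaries have disjoint supports. So, for a suitable $R_2$, each piece meeting $B(o,R_2)$ is a cocycle on the whole of $M$. By duality it is a compactly supported cycle of positive dimension. In degree $0$ this cycle has top dimension, and is therefore zero.

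A ball of radius $\rho\geq2$ in $M$ contracts, along the paths $s\mapsto\exp(sY)$ and their left translates, inside a ball of radius $\rho^C$. The latter contains at most $\rho^C$ simplices. Hence each of our pieces is the coboundary of a cochain of small support. Let $\zeta$ be the sum of these cochains.\epr

By Lemma~\ref{local}(a), $f$ induces a chain map $C_*(M)\to C_*(X^*)$ that sends vertices to vertices, and each simplex $\sigma$ to a chain within bounded distance of $f(\sigma)$. By duality, its transpose is a family of maps
$$f^*:C_j(X)\to C^{n-j}(M),\qquad\delta f^*=f^*\partial.$$
Since $f$ is regular, $|f^*\tau|\leq C$ for every simplex $\tau$. Since $o$ is sent to a single vertex of $X^*$,
\begin{equation}\label{one}
\sum_{\dim\tau=n}(f^*\tau)(o)=1.
\end{equation}

Let $S$ be the set of simplices $\tau$ such that $f^*\tau$ does not vanish on $B(o,R)$. As $M$ has polynomial growth, $|S|\leq R^C$. Apply Proposition~\ref{pushprop} to $S$, with $\beta=0$. Extend $P$ by zero in degrees at least $r$ (if $r=0$, take $P=0$), and put
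$$\Phi=f^*\circ(\id+\partial P+P\partial).$$
Then $\delta\Phi=\Phi\partial$, and $|\Phi\tau|$ is small for all $\tau$. By (ii), the support of $\Phi\tau$ meets $B(o,R)$ for only finitely many $\tau$. By (i), $\Phi\tau$ vanishes on $B(o,R)$ when $\dim\tau<r$. Finally, $\Phi=f^*$ in degree $n$, because $r\leq n-1$.

We construct by induction linear maps $h_j:C_j(X)\to C^{n-j-1}(M)$ and radii $R_j$, such that for every $j$-simplex $\tau$
\begin{equation}\label{homotopy}
\Phi\tau=\delta h_j\tau+h_{j-1}\partial\tau\qquad\text{on }B(o,R_j).
\end{equation}
We require that $|h_j\tau|$ and $R-R_j$ be small, and that $h_j$ vanish on all but finitely many simplices. For $j<r$, take $h_j=0$ and $R_j=R$. For $r\leq j\leq n$, the cochain $\xi=\Phi\tau+h_{j-1}\partial\tau$ has small support, and its degree is $n-j\leq q<\dim M$. By (\ref{homotopy}) in degree $j-1$,
$$\delta\xi=\Phi\partial\tau+\delta h_{j-1}\partial\tau=h_{j-2}\partial\partial\tau=0\qquad\text{on }B(o,R_{j-1}).$$
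Lemma~\ref{clusters} then provides $h_j\tau$ and $R_j$.

If $R$ is large enough, then $R_n>0$. As $h_n=0$, evaluating (\ref{homotopy}) at $o$ gives
$$(f^*\tau)(o)=(h_{n-1}\partial\tau)(o)$$
for every $n$-simplex $\tau$. Sum over all $\tau$, noting that only finitely many terms are non-zero. The left-hand sides add up to $1$ by (\ref{one}). The right-hand sides add up to $0$, because every $(n-1)$-simplex is a face of exactly two $n$-simplices. This contradiction proves the theorem.\epr

\end{document}
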